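\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\Cal#1{{\mathcal#1}}
\def\Z{{\mathbb Z}}
\def\St{\operatorname{St}}
\def\Stab{\operatorname{Stab}}
\def\sd{\mathbin{\triangle}}
\newcommand{\inv}{^{-1}}

\begin{document}

\title{Artin groups of XXL type are linear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Artin group, linear group, virtually special group, Davis complex}
\subjclass{20F36, 20F65}

\begin{abstract}
We show that an Artin group whose defining labels are all at least $5$ has a
finite index subgroup which embeds in a right-angled Artin group. In
particular it is linear over $\Z$. The same holds for every Artin group with
hyperbolic Coxeter group in which the labels below $5$ occur only on edges
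lying in no triangle of the defining graph. The proof uses the hyperbolicity of
the Davis complex to retract a finite index subgroup onto the group carried by
the star of a vertex, and then assembles these retractions along the walls.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $\Delta$ be a finite simplicial graph with vertex set $S$, each edge
$\{s,t\}$ of which has an integer label $m_{st}\geq 2$. The \emph{Artin group}
$G(\Delta)$ has generators $\sigma_s$, $s\in S$, and for each edge one relation
$\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots$, with $m_{st}$
letters on each side. Its quotient by the squares of the generators is the
\emph{Coxeter group} $W(\Delta)$. The Artin group is \emph{right-angled} if all
labels equal $2$, and of \emph{XXL type} if all labels are at least $5$. We call
a group \emph{virtually special} if it has a finite index subgroup which embeds
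in a finitely generated right-angled Artin group. No cocompactness is implied.

Every Coxeter group is linear, and it is an old question whether every Artin
group is. The answer is yes for braid groups (Bigelow \cite{Big}, Krammer
\cite{Kra}) and for all Artin groups of finite type (Cohen and Wales \cite{CW},
Digne \cite{Dig}), hence also for the few affine families which embed in these.
It is yes for right-angled Artin groups, which are linear over $\Z$
\cite{HsW,DJ}. When $\Delta$ is a tree, $G(\Delta)$ is the group of a graph
manifold with boundary, and so is virtually special by work of Liu \cite{Liu}
and of Przytycki and Wise \cite{PW}. The $K(\pi,1)$ conjecture and the word
problem have recently been settled for all Artin groups \cite{O1,O2}, by means
of an action on a homotopy category. That work does not give a faithful finite
dimensional representation, and we do not use it.

Artin groups with large labels have been studied by geometric means instead.
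Kapovich and Schupp \cite{KS} proved that $G(\Delta)$ is weakly hyperbolic
relative to its finite type parabolic subgroups when all labels are at least
$7$. Charney and Crisp \cite{CC} showed that a $2$-dimensional Artin group has
this property exactly when its Coxeter group is hyperbolic. Haettel \cite{Hae2}
proved that groups of XXL type are CAT(0), and Jankiewicz \cite{Jan} proved
residual finiteness for many Artin groups on three generators. As far as we
know, linearity was not known for any graph containing a triangle with labels
at least $5$. We prove the following.

\begin{thm}\label{Thm:main}
Suppose that
\begin{itemize}
\item[(H1)] every edge of $\Delta$ which lies in a triangle has label at least $5$, and
\item[(H2)] $\Delta$ has no circuit of length four with all labels equal to $2$.
\end{itemize}
Then $G(\Delta)$ is virtually special.
\end{thm}

Under (H1) the group $G(\Delta)$ is free or $2$-dimensional. Condition (H2) then
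says precisely that $W(\Delta)$ is hyperbolic, or equivalently that the Deligne
complex is Gromov hyperbolic \cite[Proposition 3.1]{CC}. The theorem therefore
applies to all groups of XXL type, including those of Kapovich and Schupp. It
also applies to all triangle-free graphs with hyperbolic Coxeter group, whatever
their labels.

\begin{cor}\label{Cor:main}
Let $G$ be an Artin group of XXL type, or more generally one satisfying
{\rm(H1)} and {\rm(H2)}. Then
\begin{itemize}
\item[(1)] $G$ embeds in $GL_n(\Z)$ for some $n$;
\item[(2)] $G$ acts metrically properly on a finite dimensional CAT(0) cube
complex, and so has the Haagerup property;
\item[(3)] every subgroup of $G$ either is virtually abelian or has a finite
index subgroup mapping onto a non-abelian free group.
\end{itemize}
\end{cor}

The action in (2) cannot in general be made cocompact. By Huang, Jankiewicz and
Przytycki \cite{HJP} and Haettel \cite{Hae1}, a $2$-dimensional Artin group
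whose graph contains a triangle is not virtually cocompactly cubulated. Our
argument does not reach triangles with a label below $5$, nor Artin groups of
higher dimension. The linearity question is not settled here in those cases,
and neither is the general conjecture on weak relative hyperbolicity made in
\cite{CC}.

\medskip

A word on the proof. The loops in the pure Artin group which stay over the star
of one vertex of the Davis complex form a right-angled Artin group $Q$. In
Section \ref{Sect:star} we retract a finite index subgroup of $G(\Delta)$ onto
$Q$. Like the retractions of Charney and Paris \cite{CP}, ours is obtained by
forgetting walls. However, a few extra walls must be kept, some to undo unwanted
crossings and some to make the construction periodic. In Section
\ref{Sect:embed} we take the product of all translates of this retraction and
adjoin one letter for each orbit of walls, as Haglund and Wise \cite{HW} do for
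Coxeter groups. Hyperbolicity enters only through two statements about walls,
Propositions \ref{Prop:far} and \ref{Prop:sep}. They are needed in Section
\ref{Sect:star}, but concern the Coxeter group alone, and we postpone them to
Section \ref{Sect:hyp}.

\section{Walls in the Davis complex}\label{Sect:walls}

From now on $\Delta$ satisfies (H1) and (H2). Write $G=G(\Delta)$ and
$W=W(\Delta)$, and let $\rho:G\to W$ be the projection $\sigma_s\mapsto s$. An
edge of $\Delta$ is \emph{thick} if it lies in a triangle. We refer to
\cite{Dav} for the standard facts about $W$ recalled here.

By (H1), no three generators generate a finite subgroup of $W$. So the Davis
complex $\Sigma$ has vertex set $W$, an edge $\{w,ws\}$ of \emph{type} $s$ for
each $w\in W$ and $s\in S$, and a regular $2m_{st}$-gon for each coset
$wW_{st}$, where $\{s,t\}$ is an edge of $\Delta$ and
$W_{st}=\langle s,t\rangle$. We call these polygons \emph{cells} and name them
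by their cosets. By Moussong's theorem \cite{Mou}, $\Sigma$ is CAT(0) and Gromov
hyperbolic.

A \emph{wall} is the fixed set of a reflection. It is a convex tree which cuts
$\Sigma$ into two \emph{sides}. It meets a cell, if at all, in the diameter
joining the midpoints of two opposite edges. Each edge is \emph{dual} to one
wall. Two distinct walls are either disjoint or meet in a single point, the
centre of a cell, in which case they \emph{cross}. It follows that two distinct
cells share at most one edge. The \emph{carrier} $N(H)$ of a wall $H$ is the
union of the closed edges and cells which $H$ meets.

For a vertex $v$, let $\St(v)$ be the union of the closed edges and cells
containing $v$, and let $\Cal S(v)$ be the set of walls $H$ with $v\in N(H)$. A
wall is \emph{simple at $v$} if it is dual to an edge at $v$. We write $H_s$ for
the wall dual to $\{1,s\}$. For each edge of $\Delta$ fix an order $(s,t)$ of
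its ends, and number the walls through $W_{st}$ from $1$ to $m=m_{st}$ as they
are crossed by the path $1,s,st,\dots$. The walls numbered $1,2,m-1,m$ are then
$H_s,\,sH_t,\,tH_s,\,H_t$.

Walls correspond to positive roots in the geometric representation. This has a
basis $(e_s)$ of unit vectors and an invariant form with $B(e_s,e_t)=-c_{st}$.
Here $c_{st}=\cos(\pi/m_{st})$ if $s,t$ are adjacent, and $c_{st}=1$ otherwise.
Roots of crossing walls satisfy $|B|<1$. A wall through $W_{st}$ which is not
simple at $1$ has root $ae_s+be_t$ with $a,b\geq 1$. In particular it passes
through only one cell at $1$. Thus for an edge $e$ of type $r$ at a vertex $v$,
and for $H\in\Cal S(v)$, we have:
\begin{itemize}
\item[$(*)$] If $H$ is simple at $v$, dual to the edge of type $s$, then
$e\subset N(H)$ if and only if $r$ is equal or adjacent to $s$. If $H$ is not
simple at $v$, then $e\subset N(H)$ if and only if $e$ lies in the unique cell
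at $v$ through which $H$ passes.
\end{itemize}

A \emph{corner cell} is a cell $tW_{sr}$, where $r,s,t$ span a triangle in
$\Delta$.

\begin{lemma}\label{Lem:cross}
Two walls of $\Cal S(1)$ cross if and only if they pass through a common cell at
$1$, or they are $tH_s$ and $tH_r$ for some triangle $r,s,t$. In the second case
they cross in the corner cell $tW_{sr}$.
\end{lemma}

\begin{proof}
Only the necessity needs proof, and it is clear for two simple walls. Let
$\beta=ae_s+be_t$ be a non-simple positive root of $W_{st}$. For
$r\notin\{s,t\}$ we have
\begin{equation}\label{Eq:A}
B(\beta,e_r)=-ac_{sr}-bc_{tr}\leq -1,
\end{equation}
since either one of $c_{sr},c_{tr}$ equals $1$, or $r,s,t$ span a triangle and
both exceed $\frac12$. So the wall of $\beta$ crosses neither $H_r$ nor any wall
through a cell $W_{rr'}$ with $r,r'\notin\{s,t\}$.

There remains a non-simple positive root $\gamma=a'e_r+b'e_t$ of $W_{rt}$, with
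$r\neq s$. Suppose that $\beta\neq te_s$. Then $t\beta$ is also non-simple and
positive, and $t\gamma=a'e_r+b''e_t$ with $b''\geq0$. Hence
\[
B(\beta,\gamma)=a'B(\beta,e_r)+b'B(\beta,e_t)
=a'B(t\beta,e_r)-b''B(\beta,e_t).
\]
By \eqref{Eq:A}, one of these two expressions shows that
$B(\beta,\gamma)\leq-1$. The case $\gamma\neq te_r$ is symmetric. Finally,
$tH_s$ and $tH_r$ cross exactly when $s$ and $r$ are adjacent.
\end{proof}

\begin{lemma}\label{Lem:family}
Let $F\subset\Cal S(v)$ be a set of pairwise crossing walls. Then one of the
following holds:
\begin{itemize}
\item[(i)] all walls of $F$ pass through one cell at $v$;
\item[(ii)] all walls of $F$ are simple at $v$;
\item[(iii)] there is an edge $\{v,v'\}$, contained in the carrier of every wall
of $F$, such that all walls of $F$ are simple at $v'$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $v=1$. If (i) and (ii) fail, then $F$ contains a non-simple wall, together
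with a wall missing its cell. By Lemma \ref{Lem:cross} these are $tH_s$ and
$tH_r$ for a triangle $r,s,t$. By the same lemma, a wall of $\Cal S(1)$ crossing
both is $H_t$, or is $tH_{r'}$ with $r'$ adjacent to $t$. So (iii) holds with
$v'=t$.
\end{proof}

The \emph{partner} of a corner cell $tW_{sr}$ is the wall $tK$, where $K$ is the
wall numbered $3$ through $W_{sr}$. Since $m_{sr}\geq5$, the wall $K$ is none of
$H_s,\,sH_r,\,rH_s,\,H_r$.

\begin{lemma}\label{Lem:partner}
Partners of distinct corner cells are distinct, and no partner lies in
$\Cal S(1)$. Among the partners and the walls of $\Cal S(1)$, the partner of
$tW_{sr}$ crosses only $tH_s$ and $tH_r$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lem:cross}, the only walls of $\Cal S(1)$ crossing $K$ are those
through $W_{sr}$. Now $t$ permutes the walls through the cells $W_{tu}$, so
among these walls $tK$ crosses only $tH_s$ and $tH_r$. In particular $tK$ misses
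$H_t$, and so lies on the side of $H_t$ not containing $1$. Every other wall of
$\Cal S(1)$ misses $H_t$, by Lemma \ref{Lem:cross}, and lies on the side
containing $1$. This proves the assertions about $\Cal S(1)$.

Let $t'K'$ be the partner of another corner cell. If $t'=t$, then $K$ and $K'$
are disjoint by Lemma \ref{Lem:cross}. If $t'\neq t$, then $t'K'$ misses $H_t$
by what we have just proved. Its corner cell contains the vertex $t'$, so $t'K'$
lies on the side of $H_t$ containing $1$. In both cases it is disjoint from
$tK$.
\end{proof}

\section{Retracting onto the star of a vertex}\label{Sect:star}

Each edge $\{w,ws\}$ of $\Sigma$ carries two \emph{arrows}, $w\to ws$ and
$ws\to w$, which are not regarded as inverse to one another. A \emph{path} is a
sequence of consecutive arrows, each traversed forwards or backwards. An arrow
of type $s$ \emph{reads} $\sigma_s$ forwards and $\sigma_s\inv$ backwards, so
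every path reads an element of $G$. Two paths with the same initial vertex are
\emph{equivalent} if they read the same element.

A \emph{labelling} with values in a group $A$ is a map $\lambda$ from arrows to
$A$ with the following property. For each cell, and each vertex $w$ of it, the
two forward paths around the cell from $w$ to the opposite vertex have the same
product of labels. These two paths read the two sides of a defining relation of
$G$. So the product $\lambda(\omega)$ of the labels along a path, inverted on
backward arrows, depends only on the equivalence class of $\omega$. If $\lambda$
is invariant under a subgroup $U\leq W$, then evaluating it on paths starting at
$1$ gives a homomorphism $\rho\inv(U)\to A$.

Let $\tilde w\in G$ be the element read by a shortest forward path from $1$ to
$w$. Giving $w\to ws$ the label $\tilde w\sigma_s\widetilde{ws}\inv$ defines the
\emph{tautological} labelling. It takes values in $\ker\rho$, and assigns
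$\tilde ag\tilde b\inv$ to a path from $a$ to $b$ which reads $g$. If $ws$ is
longer than $w$, then the \emph{upward} arrow $w\to ws$ has label $1$, and the
\emph{downward} arrow has label $\tilde w\sigma_s^2\tilde w\inv$. We refer to
the latter as the label of the edge.

On the cell $W_{st}$ these labels may be computed in the pure Artin group
$P_{st}$ of the edge $\{s,t\}$. Let $x_1,\dots,x_m$ be the labels of the edges
of the path $1,s,st,\dots$. The group $P_{st}$ is the fundamental group of the
complement of $m$ lines through the origin of $\mathbb C^2$, and has the
standard presentation (see \cite{Ran})
\begin{equation}\label{Eq:pure}
P_{st}=\langle\, x_1,\dots,x_m \mid z=x_m\cdots x_2x_1\text{ is central}\,\rangle .
\end{equation}
The two edges dual to the $i$-th wall are meridians of the same line, so their
labels are conjugate in $P_{st}$. The Artin relation shows that both edges dual
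to $H_s$ have label $x_1=\sigma_s^2$, and that both edges dual to $H_t$ have
label $x_m=\sigma_t^2$. It also shows that $\{t,ts\}$ has label
$x_mx_{m-1}x_m\inv$.

Let $Q$ be the group obtained from the free product of the groups $P_{st}$ and
of infinite cyclic groups $\langle x_s\rangle$, $s\in S$, by identifying $x_s$
with $\sigma_s^2\in P_{st}$ for every edge $\{s,t\}$. The tautological labels on
$\St(1)$ lift to labels $\mu$ with values in $Q$. Applying the natural map
$Q\to G$, we see that
\begin{equation}\label{Eq:equiv}
\text{\emph{paths in $\St(1)$ with the same endpoints and the same $\mu$-value are equivalent.}}
\end{equation}

If $m=2$, then $P_{st}$ is free abelian on $x_1,x_m$. If $m\geq3$, we can use
\eqref{Eq:pure} to eliminate one $x_i$ with $1<i<m$ in favour of $z$. This
presents $P_{st}$ as the product of $\langle z\rangle$ with the free group on
the remaining $x_j$. When the edge is thick we eliminate $x_3$, and we also
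replace $x_{m-1}$ by $x_mx_{m-1}x_m\inv$. With these generators \emph{$Q$ is a
right-angled Artin group}. Its generators include the labels of all edges
$\{1,s\}$, and the labels of $\{s,st\}$ and $\{t,ts\}$ whenever $\{s,t\}$ is
thick. By a \emph{standard subgroup} of a right-angled Artin group we mean one
generated by a subset of the generators. Killing the other generators is a
retraction onto it.

Call a subcomplex $D\subset\St(1)$ \emph{standard} if it contains $1$ and meets
each cell $W_{st}$ either in the whole cell or in an arc through $1$. This arc
may extend at most two edges from $1$ in each direction if $\{s,t\}$ is thick,
and at most one edge otherwise. The labels of the edges of such a $D$ generate a
standard subgroup $Q_D$. An intersection $D\cap D'$ of standard subcomplexes is
standard, and the generators of $Q_{D\cap D'}$ are those common to $Q_D$ and
$Q_{D'}$. Every vertex of $D$ is reached from $1$ by upward arrows of $D$. So
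any two vertices of $D$ are joined by a path in $D$ with any prescribed
$\mu$-value in $Q_D$.

For $H\in\Cal S(1)$, let $D_H$ be the union of the edges and cells of $\St(1)$
which are contained in $N(H)$. An edge of $N(H)$ is either dual to $H$, or lies
in the cell where its dual wall crosses $H$. By Lemma \ref{Lem:cross}, $D_H$ is
therefore the union of the edges and cells at $1$ which $H$ meets, together
with, when $H=tH_s$, the edges $\{t,tr\}$ for which $r,s,t$ span a triangle. In
particular $D_H$ is standard.

\begin{prop}\label{Prop:retract}
There are a finite index subgroup $U\leq W$ and a $U$-invariant labelling
$\lambda$ with values in $Q$ such that:
\begin{itemize}
\item[(a)] $\lambda=\mu$ on $\St(1)$;
\item[(b)] for $H\in\Cal S(1)$, all arrows in $N(H)$ have labels in $Q_{D_H}$;
\item[(c)] if $H,H'\in\Cal S(1)$ and $u\in U$, then $uH=H'$ implies that $H=H'$
and that $u$ preserves the sides of $H$, while if $uH$ crosses $H'$ then $H$
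crosses $H'$.
\end{itemize}
\end{prop}

\begin{proof}
We shall repeatedly use the following remark. The two paths in the definition of
a labelling each cross every wall of the cell once, and they cross it in the
same direction. So the condition holds in a cell if the label of each arrow
depends only on its wall and its direction, and the labels on distinct walls
commute.

\smallskip\noindent\emph{Step 1: extending $\mu$ to $\Sigma$.}
For each corner cell $tW_{sr}$, define a homomorphism $\psi:P_{sr}\to Q$ as
follows. Send $x_1$ and $x_m$ to the $\mu$-labels of the edges $\{t,ts\}$ and
$\{t,tr\}$. Send $x_3$ to $\psi(x_m)\inv\psi(x_1)\inv$, and send the other $x_i$
to $1$. This respects \eqref{Eq:pure}, because $\psi(z)=1$. Translating the
tautological labels of $W_{sr}$ by $t$ and applying $\psi$, we obtain labels on
the corner cell. They are trivial on upward arrows, and on all walls other than
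$tH_s$, $tH_r$ and the partner.

Let $\Cal L_0$ consist of the walls of $\Cal S(1)$ and the partners. Each wall
of $\Cal L_0$ other than the $H_s$ has a \emph{home} cell. This is the cell at
$1$ through which it passes or, for a partner, its corner cell. Removing the
centre of the home cell divides the wall into two \emph{branches}. Each branch
meets one edge of the home cell, and that edge has already been given a label.

Now label all of $\Sigma$. Upward arrows get the label $1$, as do edges dual to
walls outside $\Cal L_0$. Every edge dual to $H_s$ gets $x_s$. Every edge
meeting a branch gets the label which that branch has in its home cell.

By Lemmas \ref{Lem:cross} and \ref{Lem:partner}, the only cells met by two walls
of $\Cal L_0$ are the cells at $1$ and the corner cells. On the former we
recover $\mu$. The only walls of $\Cal L_0$ through a corner cell are $tH_s$,
$tH_r$ and the partner. Its two edges dual to $tH_s$ lie on a single branch, and
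likewise for $tH_r$. So we recover the labels given by $\psi$. In all other
cells the remark above applies. Hence this is a labelling, and it satisfies (a).
It also satisfies (b). Indeed, the only labels in $N(H)$ which do not occur in
$D_H$ are those of corner cells, and these are words in the labels of $\{t,ts\}$
and $\{t,tr\}$, both of which lie in $D_H$.

\smallskip\noindent\emph{Step 2: making the two branches agree far away.}
Let $H\in\Cal L_0$ have branches labelled $y$ and $y'$. Then $y=hy'h\inv$ for
some $h$ in the group generated by the labels of the home cell. Fix a large
integer $n$, and consider the cells on the branch labelled $y$ which lie exactly
$n$ cells away from the home cell, counted along the tree $H$. There are
finitely many of them. In each, choose a wall $K\neq H$, and call it an
\emph{auxiliary wall of $H$}. By Proposition \ref{Prop:far}, we may take $n$ so
large that the following hold. Auxiliary walls of $H$ miss $\St(1)$, the corner
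cells, the other walls of $\Cal L_0$, and the auxiliary walls of those other
walls.

Give the label $h$ to the arrows which cross $K$ away from the home cell of $H$,
and the label $h\inv$ to the arrows which cross $K$ towards it. On the edges
dual to $H$ beyond the chosen cells, replace $y$ by $y'$. Do this for every $H$,
and call the result $\lambda_0$.

In the cell where $K$ crosses $H$, no other wall carries nontrivial labels,
since each auxiliary wall of $H$ crosses $H$ only once. The wall $K$ separates
the edge labelled $y$ from the edge labelled $y'$. So the conditions in that
cell are $yh=hy'$ and $y'h\inv=h\inv y$ for paths crossing $H$ downwards, and
are trivial for paths crossing $H$ upwards. Any other cell met by auxiliary
walls has all its labels in one cyclic group $\langle h\rangle$, and the remark
applies. Thus $\lambda_0$ is a labelling, and it still satisfies (a) and (b).

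Let $\Cal L$ be the finite set consisting of $\Cal L_0$ and the auxiliary walls.
Arrows dual to walls outside $\Cal L$ have label $1$. Each $H\in\Cal L$ has a
pair of \emph{generic labels}, one for each direction of crossing, which are
carried by all but finitely many of its arrows.

\smallskip\noindent\emph{Step 3: making the labelling periodic.}
Choose a finite subcomplex $C$ containing $\St(1)$, every cell in which two
walls of $\Cal L$ cross, and every cell containing an arrow of a wall of
$\Cal L$ whose label is not generic. Proposition \ref{Prop:sep} gives a finite
index subgroup $U$, and subgroups $Z_H\leq U$ preserving $H$ and its sides, such
that for $u\in U$ and $H,H'\in\Cal L$,
\begin{gather*}
uC\cap C\neq\emptyset\ \Rightarrow\ u=1,\qquad\quad
uN(H)\cap C\neq\emptyset\ \Rightarrow\ u\in Z_H,\\
uN(H)\cap N(H')\neq\emptyset\ \Rightarrow\ u\in Z_{H'}Z_H .
\end{gather*}
The last implication gives (c), for all walls of $\Cal L$. It also shows that
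two walls of $U\Cal L$ can cross only in a cell of $UC$.

Define $\lambda$ on $uC$ by translating $\lambda_0|_C$. Outside $UC$, give the
arrows dual to $uH$, for $H\in\Cal L$, the generic labels of $H$, and give all
other arrows the label $1$. By the first implication and (c), $\lambda$ is well
defined and $U$-invariant. The condition for a labelling holds in the cells of
$UC$. Any other cell meets at most one wall of $U\Cal L$. By the second
implication and the choice of $C$, its arrows carry the generic labels on that
wall and trivial labels elsewhere, including on any edges which it shares with
$UC$. So $\lambda$ is a labelling, and (a) holds.

For (b), let $H\in\Cal S(1)$ and consider a cell through which $H$ passes. If it
lies in $uC$, then $u\in Z_H$, so its labels are $\lambda_0$-labels of $N(H)$.
Otherwise its nontrivial labels are generic labels of $H$. In both cases they
lie in $Q_{D_H}$.
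\end{proof}

By (a), the homomorphism $\rho\inv(U)\to Q$ defined by $\lambda$ is a left
inverse to the natural map $Q\to\ker\rho$. So $Q$, and with it each $P_{st}$, is
a retract of a finite index subgroup of $G$.

\section{The embedding}\label{Sect:embed}

Let $U_0$ be the intersection of the conjugates of $U$ in $W$. For each coset
$vU_0$, put $\lambda_v(f)=\lambda(v\inv f)$. Together these form a
$U_0$-invariant labelling $\varphi=(\lambda_v)$ with values in the right-angled
Artin group $A_0=Q^{W/U_0}$. For a wall $H$, let $A_H$ be the smallest standard
subgroup of $A_0$ containing the $\varphi$-labels of all arrows in $N(H)$. It
depends only on the $U_0$-orbit of $H$.

Let $A$ be the right-angled Artin group obtained from $A_0$ by adding one
generator $\tau_H$ for each of the finitely many $U_0$-orbits of walls. We
require $\tau_H$ to commute with $A_H$, and to commute with $\tau_{H'}$ whenever
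$H$ crosses $H'$. Since $U_0$ is normal, Proposition \ref{Prop:retract}(c) gives
the following for every vertex $v$.
\begin{itemize}
\item[$(**)$] Distinct walls $H,H'\in\Cal S(v)$ have distinct letters
$\tau_H,\tau_{H'}$, and these commute only if $H$ crosses $H'$.
\end{itemize}
It also shows that no element of $U_0$ exchanges the sides of a wall. So we may
choose a $U_0$-invariant sign $\epsilon_H(a)=\pm1$, for walls $H$ and vertices
$a$, which records the side of $H$ containing $a$. For an arrow $f$ starting at
$a$ and dual to $H$, set
\[
\Phi(f)=\varphi(f)\,\tau_H^{\epsilon_H(a)} .
\]
The letters of the walls through a cell commute with one another and with the
$\varphi$-labels of that cell. Hence $\Phi$ is a $U_0$-invariant labelling. As
$\rho\inv(U_0)$ has finite index in $G$, Theorem \ref{Thm:main} follows from the
next statement.

\begin{thm}\label{Thm:inj}
The homomorphism $\Phi:\rho\inv(U_0)\to A$ is injective.
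\end{thm}

The proof uses a device which lets a path cross a wall earlier or later than the
letter of that wall is recorded. It is modelled on the cube complex of Niblo and
Reeves \cite{NR}, although we need no facts about that complex.

A \emph{state} is a pair $(a,F)$, where $a$ is a vertex and $F\subset\Cal S(a)$
is a possibly empty set of pairwise crossing walls. There are two kinds of
moves, both reversible. We write $\sd$ for symmetric difference.
\begin{itemize}
\item An edge $e=\{a,b\}$ is \emph{free} at $(a,F)$ if $e\subset N(H)$ for all
$H\in F$. A \emph{step} traverses an arrow of a free edge $e$, forwards or
backwards, and leads to the state $(b,F\sd\{H_e\})$. Here $H_e$ is the wall dual
to $e$.
\item A wall $H\in\Cal S(a)$ is \emph{flippable} at $(a,F)$ if the walls of
$F\cup\{H\}$ cross pairwise. The \emph{flip} of $H$ leads to $(a,F\sd\{H\})$.
\end{itemize}
If $H$ is flippable, then it remains so after a step along an edge of $N(H)$.

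A \emph{class} is an equivalence class of states under steps. Within a class,
the set $F=F_a$ is determined by the vertex $a$, because $F_a\sd F_b$ is the set
of walls separating $a$ from $b$. The \emph{support} of a class is the union of
its vertices, its free edges, and the cells which these edges bound. If all
walls of $F_a$ pass through a cell at $a$, then that whole cell lies in the
support.

\begin{lemma}\label{Lem:class}
The support of each class has the form $vD$, with $v\in W$ and $D$ a standard
subcomplex. The support of the class of $(v,\emptyset)$ is $\St(v)$.
\end{lemma}

\begin{proof}
We determine the free edges using $(*)$.

\emph{Case 1: the class contains $(v,\emptyset)$.} The support contains
$\St(v)$, and the free edges at $v$ and at its neighbours lie in $\St(v)$. Any
other vertex $b$ of $\St(v)$ lies in a cell $E$ at $v$, and $F_b$ consists of at
least two walls through $E$. Either one of them is not simple at $b$, or $E$ is
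a square, whose type is not thick. In both cases the free edges at $b$ lie in
$E$.

\emph{Case 2: the class contains a state $(v,F)$ whose walls are simple at $v$,
and whose set $T$ of types contains a thick edge.} An edge at $v$ is free if and
only if its type $r$ is equal or adjacent to every element of $T$. Suppose that
$T\setminus\{r\}$ has at least two elements. Then $F_{vr}$ contains two walls
which are not simple at $vr$ and pass through different cells at $vr$. So the
only free edge at $vr$ leads back to $v$.

The other possibility is that $T=\{s,t\}$ and $r\in T$, so that we enter the
cell $E=vW_{st}$. Number its walls from $1$ to $m$ along either side, starting
at $v$, so that $F=\{1,m\}$. At the vertex $b$ reached after $k<m$ edges we have
$F_b=\{2,\dots,k\}\cup\{m\}$, while the simple walls are $k$ and $k+1$. After
$m$ edges we have $F_b=\{2,\dots,m-1\}$, while the simple walls are $1$ and $m$.
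Since $m\geq5$, the set $F_b$ always contains a non-simple wall, so the free
edges at $b$ lie in $E$. The support thus consists of edges at $v$, together
with $E$ if $|T|=2$.

\emph{Case 3: neither of the above.} By Lemma \ref{Lem:family}, after at most
one step we reach a state whose walls are all simple or all pass through one
cell. A set of simple walls with at most one element falls under Case 1, and one
with at least three elements falls under Case 2. So we may assume that all the
walls pass through a cell $E$. At each vertex $b$ of $E$, the set $F_b$ either
contains a non-simple wall, or consists of the two simple walls of a cell whose
type is not thick. So the support is $E$.
\end{proof}

\begin{lemma}\label{Lem:split}
Let $\omega$ be a sequence of steps in a class with support $vD$, where $D$ is
standard. Suppose that $H$ is flippable at its initial state, and that $H'$ is
flippable at its final state. Then $H,H'\in\Cal S(v)$. If moreover
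$\varphi(\omega)\in A_HA_{H'}$, then $\omega$ is equivalent to a sequence of
steps $\omega'\omega''$ in the same class, with $\omega'$ in $N(H)$ and
$\omega''$ in $N(H')$.
\end{lemma}

\begin{proof}
Let $(a,F)$ be the initial state, and apply Lemma \ref{Lem:family} to
$F\cup\{H\}$. In each of the three cases there is a sequence of steps from
$(a,F)$ which stays in $N(H)$ and ends with an edge dual to $H$. These steps lie
in $vD\subset\St(v)$. Hence $H\in\Cal S(v)$ and $v\inv a\in D\cap D_{v\inv H}$.
The same argument applies to $H'$ and the final vertex $b$.

Write $D_1=D_{v\inv H}$ and $D_2=D_{v\inv H'}$. Project the relation
$\varphi(\omega)\in A_HA_{H'}$ to the factor of $A_0$ indexed by $vU_0$. By
Proposition \ref{Prop:retract}(a) and (b), we obtain
$\mu(v\inv\omega)\in Q_{D_1}Q_{D_2}$. This element also lies in $Q_D$. Applying
the retraction onto $Q_D$, we find that $\mu(v\inv\omega)=h_1h_2$ with
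$h_i\in Q_{D\cap D_i}$.

Choose a path in $D\cap D_1$ from $v\inv a$ to $1$ with value $h_1$, and a path
in $D\cap D_2$ from $1$ to $v\inv b$ with value $h_2$. By \eqref{Eq:equiv},
their translates by $v$ are the required $\omega'$ and $\omega''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:inj}]
Put $\tau(a,F)=\prod_{H\in F}\tau_H^{\epsilon_H(a)}$, a product of commuting
letters. A step $f$ from $(a,F)$ to $(b,F')$ satisfies
\[
\tau(a,F)\inv\,\Phi(f)\,\tau(b,F')=\varphi(f),
\]
because its edge lies in the carrier of every wall involved. A flip of $H$
multiplies $\tau(a,F)$ by $\tau_H^{\pm1}$.

Let $g\in\ker\Phi$. Any path from $1$ which reads $g$ can be turned into a
sequence of moves from $(1,\emptyset)$ to $(\rho(g),\emptyset)$, by following
each arrow with the flip of its wall. Among all sequences of moves between these
two states whose steps read $g$, choose one with the least number $k$ of flips.
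Let $H_1,\dots,H_k$ be the flipped walls, and let $\omega_0,\dots,\omega_k$ be
the sequences of steps before, between and after the flips. Then
\begin{equation}\label{Eq:word}
1=\Phi(g)=\varphi(\omega_0)\,\tau_{H_1}^{\pm1}\,\varphi(\omega_1)\cdots
\tau_{H_k}^{\pm1}\,\varphi(\omega_k).
\end{equation}
If $k=0$, then $\omega_0$ lies in the class of $(1,\emptyset)$ and ends at a
state with $F=\emptyset$. So it is a loop in $\St(1)$ with $\mu(\omega_0)=1$,
and $g=1$ by \eqref{Eq:equiv}. We suppose that $k>0$ and derive a contradiction.

Let $L_H$ be the subgroup of $A$ generated by $A_H$ and by the letters
$\tau_{H'}\neq\tau_H$ which commute with $\tau_H$. The group $A$ is an HNN
extension in which the stable letter $\tau_H$ centralises $L_H$. A \emph{pinch}
is a subword $\tau_H^{\epsilon}u\tau_H^{-\epsilon}$ such that $u$ does not
involve $\tau_H$ and represents an element of $L_H$. By Britton's lemma
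\cite[IV.2]{LS}, the word \eqref{Eq:word} contains a pinch. Choose one, between
flips $i$ and $j$, with $j-i$ least, and put $H=H_i$. Then
\[
u=\varphi(\omega_i)\,\tau_{H_{i+1}}^{\pm1}\cdots\tau_{H_{j-1}}^{\pm1}\,
\varphi(\omega_{j-1})\ \in\ L_H
\]
contains no pinch. By Britton's lemma again, each letter $\tau_{H_l}$ with
$i<l<j$ belongs to $L_H$. We shall push the part of the sequence between flips
$i$ and $j$ into $N(H)$. Note that $H$ is flippable at the start of $\omega_i$.

Suppose that $j>i+1$, and put $H'=H_{i+1}$. Write $u$ as a word in the
generators of $L_H$, and delete pairs of letters $\tau_{H'}^{\pm1}$ until no
pinch for $\tau_{H'}$ remains. Let $u_0\in L_H$ be the part preceding the first
remaining $\tau_{H'}^{\pm1}$. We now have two reduced expressions for $u$ in the
HNN extension with stable letter $\tau_{H'}$. Comparing their first syllables
gives $\varphi(\omega_i)\in u_0L_{H'}$. Killing all the letters $\tau$, we get
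$\varphi(\omega_i)\in A_HA_{H'}$.

By Lemma \ref{Lem:split}, we may replace $\omega_i$ by $\omega'\omega''$, with
$\omega'$ in $N(H)$ and $\omega''$ in $N(H')$. The same lemma and $(**)$ show
that $H$ crosses $H'$. At the state where $\omega'$ ends, both $H$ and $H'$ are
flippable. Since $\omega''$ lies in $N(H')$, we may flip $H'$ at this state and
take the steps $\omega''$ afterwards, as the beginning of $\omega_{i+1}$. The
number of flips is unchanged, and $H$ is flippable at the start of the new
$\omega_{i+1}$. The part of $u$ following flip $i+1$ contains no pinch. It lies
in $L_H$, because $u$, $\varphi(\omega')$ and $\tau_{H'}$ do. So we may repeat
the argument with $i+1$ in place of $i$,  keeping the same wall $H$.

We end with $\omega_i,\dots,\omega_{j-2}$ in $N(H)$, with $H$ flippable at the
start of $\omega_{j-1}$, and with $\varphi(\omega_{j-1})\in L_H\cap A_0=A_H$.
The walls $H$ and $H_j$ have the same letter, so they are equal by Lemma
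\ref{Lem:split} and $(**)$. By Lemma \ref{Lem:split} once more, we may take
$\omega_{j-1}$ to lie in $N(H)$ as well.

Now every step between flips $i$ and $j$ lies in $N(H)$, and $H$ is flippable at
every state between them. Delete these two flips of $H$, and replace each
intermediate state $(a,F)$ by $(a,F\sd\{H\})$. The result is a sequence of moves
with the same end states, reading $g$, and with $k-2$ flips. This contradicts
the choice of $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:main}]
A finitely generated right-angled Artin group embeds in some $GL_n(\Z)$
\cite{HsW,DJ}. It acts metrically properly on the universal cover of its
Salvetti complex. Each of its subgroups is free abelian or maps onto a
non-abelian free group \cite{AM}. These properties pass to $\rho\inv(U_0)$.
Statement (3) follows at once. Statements (1) and (2) follow by inducing the
representation and the action to $G$.
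\end{proof}

\section{Walls in a hyperbolic Coxeter group}\label{Sect:hyp}

It remains to prove the two statements used in Section \ref{Sect:star}. We give
$\Sigma$ its CAT(0) metric, write $(y|y')_x$ for the Gromov product, and let
$\delta$ be a constant for the four point hyperbolicity condition.

The stabiliser $\Stab(H)$ of a wall is the centraliser of its reflection. It is
transitive on the edges of a given type dual to $H$, so it acts cocompactly on
$H$ and on $N(H)$. Since $H$ is convex, $\Stab(H)$ is quasiconvex.

\begin{lemma}\label{Lem:overlap}
If $H\neq H'$ are walls and $x\in\Sigma$, then $(y|y')_x$ is bounded as $y$ and
$y'$ range over fixed neighbourhoods of $H$ and $H'$.
\end{lemma}

\begin{proof}
By quasiconvexity and cocompactness, it is enough to show that
$\Stab(H)\cap\Stab(H')$ is finite. If it is not, then it contains an element $w$
of infinite order, which commutes with both reflections $r$ and $r'$. If $rr'$
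has finite order, then the walls cross, and $w$ fixes the crossing point. This
is impossible. Otherwise, since the centraliser of $w$ is virtually cyclic, a
nontrivial power of $w$ equals a power of $rr'$. Then $r$ both centralises and
inverts this power, which is again impossible.
\end{proof}

\begin{lemma}\label{Lem:chain}
Let $k\geq3$, and let $y_0,\dots,y_k$ be points with
$(y_{i-1}|y_{i+1})_{y_i}\leq\kappa$ for $0<i<k$ and
$d(y_i,y_{i+1})>4(\kappa+\delta)$ for $0<i<k-1$. Then
\[
d(y_0,y_k)\ \geq\ \sum_{i=0}^{k-1} d(y_i,y_{i+1})-2(k-1)(\kappa+\delta)\ >\ 0 .
\]
\end{lemma}

\begin{proof}
We claim that $(y_0|y_{i+1})_{y_i}\leq\kappa+\delta$ for $0<i<k$. This is true
for $i=1$. If it is true for $i-1$, then
$(y_0|y_{i-1})_{y_i}=d(y_{i-1},y_i)-(y_0|y_i)_{y_{i-1}}>\kappa+\delta$, and the
four point condition at $y_i$ gives the claim for $i$. Summing the resulting
inequalities
$d(y_0,y_{i+1})\geq d(y_0,y_i)+d(y_i,y_{i+1})-2(\kappa+\delta)$ proves the
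lemma.
\end{proof}

\begin{prop}\label{Prop:far}
Let $\Cal L$ be a finite set of walls and $C$ a finite subcomplex. There is a
number $d_0$ with the following property. Suppose that a wall $K$ crosses
$H\in\Cal L$ at a point $x$ with $d(1,x)\geq d_0$. Then $K$ is disjoint from $C$
and from the other walls of $\Cal L$. It is also disjoint from any wall $K'$
which crosses some $H'\in\Cal L\setminus\{H\}$ at a point $x'$ with
$d(1,x')\geq d_0$.
\end{prop}

\begin{proof}
Up to the action of $W$, there are only finitely many pairs of crossing walls.
Also, the vertex $1$ is at bounded distance from the walls of $\Cal L$. So Lemma
\ref{Lem:overlap} gives a constant $\kappa$, independent of $K$ and $x$, such
that $(1|y)_x\leq\kappa$ for all $y\in K$. Enlarging $\kappa$, we also have
$(y|x)_1\leq\kappa$ whenever $y$ lies in $C$ or in a wall of
$\Cal L\setminus\{H\}$. Take $d_0>4(\kappa+\delta)$. If a point $y$ of $K$ lay
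in $C$ or in another wall of $\Cal L$, then the sequence $y,1,x,y$ would
contradict Lemma \ref{Lem:chain}. If it lay in $K'$, so would the sequence
$y,x,1,x',y$.
\end{proof}

The next proof combines a ping-pong argument of the kind used by Gitik
\cite{Git} with the following theorem of Haglund and Wise \cite{HW}: \emph{every
quasiconvex subgroup of a hyperbolic Coxeter group is an intersection of
subgroups of finite index.}

\begin{prop}\label{Prop:sep}
Let $\Cal L$ be a finite set of walls and $C$ a finite subcomplex. There are a
finite index subgroup $U\leq W$ and, for each $H\in\Cal L$, a subgroup
$Z_H\leq U$ preserving $H$ and each of its sides, with the following property.
Put $X_H=N(H)$, $X_*=C$ and $Z_*=1$. Then for all $u\in U$ and
$\alpha,\beta\in\Cal L\cup\{*\}$,
\[
uX_\alpha\cap X_\beta\neq\emptyset\quad\Longrightarrow\quad u\in Z_\beta Z_\alpha .
\]
\end{prop}

\begin{proof}
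Put $Y_H=N(H)\cup\Stab(H)$, viewing $\Stab(H)$ as a set of vertices, and put
$Y_*=C$. By Lemma \ref{Lem:overlap}, there is a constant $\kappa$ bounding
$(y|y')_1$ for all $y\in Y_\alpha$ and $y'\in Y_\beta$ with $\alpha\neq\beta$.
Since $W$ is residually finite, it has a finite index subgroup $W_1$ whose
nontrivial elements move the vertex $1$ by more than $4(\kappa+\delta)$. Let
$Z_H$ be the subgroup of $W_1$ preserving $H$ and its sides. It acts cocompactly
on $N(H)$. Let $\Lambda$ be the subgroup generated by all the $Z_H$.

Consider a product $z_1\cdots z_n$, with $1\neq z_i\in Z_{H_i}$ and
$H_i\neq H_{i+1}$. The points $1,z_1,z_1z_2,\dots$ are more than
$4(\kappa+\delta)$ apart consecutively, and the Gromov products at the corners
are at most $\kappa$. By the estimate in Lemma \ref{Lem:chain}, the broken
geodesic through them is a quasigeodesic, with constants independent of the
product. Each of its segments stays within a bounded distance of $\Lambda$,
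because the $Z_H$ are quasiconvex. So $\Lambda$ is quasiconvex.

Next, the required implication holds for $u\in\Lambda$. Indeed, suppose that
$u\notin Z_\beta Z_\alpha$. After multiplying on the left by an element of
$Z_\beta$ and on the right by one of $Z_\alpha$, we may write $u=z_1\cdots z_n$
as above, with $n\geq1$, $H_1\neq\beta$ and $H_n\neq\alpha$. If there were a
point $y\in uX_\alpha\cap X_\beta$, then the sequence
$y,\,1,\,z_1,\,z_1z_2,\dots,u,\,y$ would contradict Lemma \ref{Lem:chain}.

Finally, by cocompactness, the elements $w\in W$ with
$wX_\alpha\cap X_\beta\neq\emptyset$ form finitely many double cosets
$Z_\beta wZ_\alpha$. Choose a representative of each, for all $\alpha$ and
$\beta$. By the theorem of Haglund and Wise, some finite index subgroup $U$
contains $\Lambda$ and omits every representative not in $\Lambda$. If $u\in U$
and $uX_\alpha$ meets $X_\beta$, then the representative of the double coset of
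$u$ lies in $U$, and hence in $\Lambda$. So $u\in\Lambda$, and the previous
paragraph applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} Y.~Antol\'{\i}n and A.~Minasyan, \emph{Tits alternatives for graph
products}, J. Reine Angew. Math. \textbf{704} (2015).

\bibitem{Big} S.~Bigelow, \emph{Braid groups are linear}, J. Amer. Math. Soc.
\textbf{14} (2001).

\bibitem{CC} R.~Charney and J.~Crisp, \emph{Relative hyperbolicity and Artin
groups}, Geom. Dedicata \textbf{129} (2007).

\bibitem{CP} R.~Charney and L.~Paris, \emph{Convexity of parabolic subgroups in
Artin groups}, Bull. Lond. Math. Soc. \textbf{46} (2014).

\bibitem{CW} A.~M.~Cohen and D.~B.~Wales, \emph{Linearity of Artin groups of
finite type}, Israel J. Math. \textbf{131} (2002).

\bibitem{Dav} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups},
Princeton University Press, 2008.

\bibitem{DJ} M.~W.~Davis and T.~Januszkiewicz, \emph{Right-angled Artin groups
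are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra
\textbf{153} (2000).

\bibitem{Dig} F.~Digne, \emph{On the linearity of Artin braid groups},
J. Algebra \textbf{268} (2003).

\bibitem{Git} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra
\textbf{217} (1999).

\bibitem{Hae1} T.~Haettel, \emph{Virtually cocompactly cubulated Artin--Tits
groups}, Int. Math. Res. Not. (2021).

\bibitem{Hae2} T.~Haettel, \emph{XXL type Artin groups are CAT(0) and
acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{72} (2022).

\bibitem{HW} F.~Haglund and D.~T.~Wise, \emph{Coxeter groups are virtually
special}, Adv. Math. \textbf{224} (2010).

\bibitem{HsW} T.~Hsu and D.~T.~Wise, \emph{On linear and residual properties of
graph products}, Michigan Math. J. \textbf{46} (1999).

\bibitem{HJP} J.~Huang, K.~Jankiewicz and P.~Przytycki, \emph{Cocompactly
cubulated 2-dimensional Artin groups}, Comment. Math. Helv. \textbf{91} (2016).

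\bibitem{Jan} K.~Jankiewicz, \emph{Residual finiteness of certain 2-dimensional
Artin groups}, Adv. Math. \textbf{405} (2022).

\bibitem{KS} I.~Kapovich and P.~Schupp, \emph{Relative hyperbolicity and Artin
groups}, Geom. Dedicata \textbf{107} (2004).

\bibitem{Kra} D.~Krammer, \emph{Braid groups are linear}, Ann. of Math.
\textbf{155} (2002).

\bibitem{Liu} Y.~Liu, \emph{Virtual cubulation of nonpositively curved graph
manifolds}, J. Topol. \textbf{6} (2013).

\bibitem{LS} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial group theory},
Springer, 1977.

\bibitem{Mou} G.~Moussong, \emph{Hyperbolic Coxeter groups}, Ph.D. thesis, Ohio
State University, 1988.

\bibitem{NR} G.~A.~Niblo and L.~D.~Reeves, \emph{Coxeter groups act on CAT(0)
cube complexes}, J. Group Theory \textbf{6} (2003).

\bibitem{O1} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$
conjecture}, preprint, 2026, github.com/openai/math.

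\bibitem{O2} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint,
2026, github.com/openai/math.

\bibitem{PW} P.~Przytycki and D.~T.~Wise, \emph{Graph manifolds with boundary
are virtually special}, J. Topol. \textbf{7} (2014).

\bibitem{Ran} R.~Randell, \emph{The fundamental group of the complement of a
union of complex hyperplanes}, Invent. Math. \textbf{69} (1982); correction,
ibid. \textbf{80} (1985).

\end{thebibliography}

\end{document}
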